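# Existence and uniqueness of Brownian motion on unconstrained Sierpiński carpets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which unconstrained Sierpiński carpets in $\mathbb R^d$ carry a diffusion with sub-Gaussian heat kernel estimates: the cubes must be locally connected through contacts of codimension at most two. On these carpets the symmetric self-similar Dirichlet form exists and is unique up to a constant. We also prove a sharp existence criterion for $p$-energies for all $1<p<\infty$.

## 1. Results

Fix integers $d\ge2$ and $k\ge3$. Let $Q=[0,1]^d$ and let $G$ be its symmetry group. Distances are measured in the sup norm. Let $\Psi_i(x)=x/k+a_i$, $1\le i\le N$, with $N<k^d$. Assume that the cubes $Q_i=\Psi_iQ\subset Q$ have disjoint interiors, and that their union is connected, is $G$-invariant and contains $\partial Q$. The attractor $K=\bigcup_i\Psi_iK$ is an *unconstrained carpet*. Its inner cubes need not lie on a grid. Let $d_H=\log_kN$, and let $\mu$ be the normalized Hausdorff measure on $K$.

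The **contact dimension** $j=j(K)$ is the largest $j\in\{0,\dots,d-1\}$ with the following property. For every point $x$, any two cubes $Q_i$ containing $x$ are joined by a chain of such cubes whose consecutive intersections have dimension at least $j$. Thus $j\ge1$ means that $\bigcup_iQ_i$ has no local cut-point.

As in [CQ3], an *SsDF* is a regular, conservative, irreducible Dirichlet form $(\mathcal E,\mathcal F)$ on $L^2(K,\mu)$ such that, for some $r>0$,
$$\mathcal F\cap C(K)=\{f\in C(K):f\circ\Psi_i\in\mathcal F\ \ \forall i\},\qquad \sum_i\mathcal E(f\circ\Psi_i)=r\,\mathcal E(f)\ \text{ on this set.}$$
The sub-Gaussian estimate with exponent $\beta>1$ is, for $0<t\le1$,
$$\frac{c_1}{t^{d_H/\beta}}e^{-c_2(|x-y|^\beta/t)^{1/(\beta-1)}}\le p_t(x,y)\le\frac{c_3}{t^{d_H/\beta}}e^{-c_4(|x-y|^\beta/t)^{1/(\beta-1)}}.\tag{HK}$$

### Previous results

Cao and Qiu proved existence, and uniqueness among symmetric self-similar resistance forms, for $d=2$ [CQ1, CQ2]. For $d=3$ and $j\ge1$ they constructed an SsDF satisfying (HK) [CQ3]. Their proof needs $d_H<\beta+1$. It leaves $d\ge4$ open and does not give uniqueness.

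For generalized Sierpiński carpets, whose cubes lie on the grid and are locally connected through whole faces, existence is due to Barlow and Bass [BB]. Uniqueness is due to Barlow, Bass, Kumagai and Teplyaev [BBKT]. Following [Ki, MS], Murugan [Mu] recently obtained regular self-similar $p$-energies with Poincaré inequalities on those carpets for all $p$. Yang [Y] proved uniqueness of the $p$-energy on the standard planar carpet. These theorems do not cover off-grid cubes or connections through lower-dimensional contacts.

### New results

**Theorem A.** *For an unconstrained carpet $K\subset\mathbb R^d$, $d\ge2$, the following are equivalent.*

1. *$j(K)\ge d-2$.*
2. *$K$ carries a $G$-invariant, strongly local SsDF satisfying (HK).*
3. *Some strongly local regular Dirichlet form on $L^2(K,\mu)$ satisfies (HK) for some $\beta$.*

*In this case the $G$-invariant SsDF is unique up to a positive constant, with no heat kernel or spectral gap assumption. Its walk dimension $d_W=\beta$ satisfies $d-3<d_H-d_W<d-2$.*

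Existence is new for $d\ge4$, where always $d_H>d_W+1$. Uniqueness is new for $d\ge3$. The theorem also shows that the hypothesis "no local cut-point" of [CQ3] is insufficient in every dimension $d\ge4$.

*Example.* Let $k=5$ and $0\le j\le d-2$, and index the grid cubes by $z\in\{-2,\dots,2\}^d$. Remove those $z\in\{-1,0,1\}^d$ that have between $1$ and $d-j-1$ nonzero coordinates. Among the remaining cubes containing a given point, each noncentral one reaches the outermost one by face-to-face steps. If the central cube is present and not alone, its best contact has dimension exactly $j$. So $j(K)=j$. For $1\le j\le d-3$ there is no local cut-point and no diffusion satisfying (HK).

Now let $1<p<\infty$. A *$p$-energy* is a $G$-invariant functional $E:C(K)\to[0,\infty]$ with $E(0)=0$ and $E(tf)=|t|^pE(f)$ for $t\neq0$, such that:

- **(E1)** $E(g)\le\sum_tE(f_t)$ whenever $|g(x)-g(y)|^p\le\sum_t|f_t(x)-f_t(y)|^p$ for all $x,y$ (finite sums);
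- **(E2)** $E(f\vee g)+E(f\wedge g)\le E(f)+E(g)$.

These are contraction properties of the kind studied in [KS]. We call $E$ *self-similar with factor $r>0$* if $\sum_iE(f\circ\Psi_i)=rE(f)$ for all $f$, and $E$ is lower semicontinuous on $C(K)$, finite on a dense set, and not identically zero.

Let $W_m$ be the set of words of length $m$, and put $Q_w=\Psi_wQ$, $K_w=\Psi_wK$ and $f^w=f\circ\Psi_w$. For self-similar $E$ and open $U$ set
$$\Gamma_f(U)=\sup_m\ r^{-m}\sum_{w\in W_m,\ K_w\subset U}E(f^w).$$
We use two conditions on balls $B=B(x,s)$ of $K$, $s\le2$, with uniform constants $A,C\ge1$:

- **(PI)** $\int_B|f-f_B|^p\,d\mu\le Cs^\beta\,\Gamma_f(AB)$ for all $f$ of finite energy, where $f_B$ is the $\mu$-average;
- **(Cap)** some continuous $\psi$ equals $1$ on $B$, vanishes off $2B$, and has energy at most $Cs^{d_H-\beta}$.

Let $F=Q\cap\{x_1=0\}$ and $F'=Q\cap\{x_1=1\}$. A *competitor* is a continuous $h:K\to[0,1]$ with $h=0$ on $F$ and $h=1$ on $F'$. Let $\kappa_n^p$ be the infimum of $\sum_{w\in W_n}(\operatorname{osc}_{K_w}h)^p$ over competitors.

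**Theorem B.** *The limit $\rho=\rho_p=\lim_n\kappa_n^{p/n}$ exists, and $2k^{d-1-p}\le\rho\le Nk^{-p}$. A self-similar $p$-energy satisfying (PI) for some $\beta$ exists if and only if*
$$\rho<k^{j(K)}.\tag{$*$}$$
*In particular, one exists if $p\ge d-j$ and none exists if $p\le d-j-1$. Under $(*)$, with $\beta=\log_k(N/\rho)$, the following hold.*

*(a) $\kappa_n^p\asymp\rho^n$. The space*
$$\mathcal B=\Big\{f\in L^p(\mu):\ \sup_{s>0}s^{-d_H-\beta}\iint_{|x-y|<s}|f(x)-f(y)|^p\,d\mu\,d\mu<\infty\Big\}$$
*is reflexive, and $\mathcal B\cap C(K)$ is dense both in $\mathcal B$ and in $C(K)$.*

*(b) There is a self-similar $p$-energy $\mathcal E_p$ with factor $\rho$, finite exactly on $\mathcal B\cap C(K)$, that satisfies (PI) and (Cap).*

*(c) Every self-similar $p$-energy $E$ has factor $\rho$, and $C^{-1}\mathcal E_p\le tE\le C\mathcal E_p$ for some $t>0$, where $C$ depends only on $K$ and $p$.*

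### Method and credit

The main new step is Theorem 6. It is a Poincaré inequality on $\partial Q$ that holds for discrete energies and for every self-similar energy, with a constant depending only on $d,k,p$. Its proof is a deterministic counterpart of the reflection coupling of [BB]. The boundary decay in Lemma 4 appears, for minimizers on grid graphs, in [Mu, Lemma 2.6]. Lemma 3 is a version of the "building brick" construction of [CQ1, CQ3]. The telescoping and weak monotonicity arguments follow [KZ, Ki, MS], and the subtraction of forms in §8 comes from [BBKT].

Beyond textbook facts we use one external result, and only for statements involving (HK).

**Theorem** (Eriksson-Bique [EB, Theorem 1.1]). *For a strongly local regular Dirichlet form on a complete, volume doubling metric measure space, the Poincaré inequality and the capacity upper bound with exponent $\beta$ are together equivalent to the sub-Gaussian upper bound with the near-diagonal lower bound.*

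On $K$ the first two conditions are (PI) and (Cap) with $p=2$ and with the usual energy measure as $\Gamma_f$. On a quasiconvex space, chaining upgrades the near-diagonal bound to the lower bound in (HK) [GT].

## 2. Geometry

A finite union of non-overlapping translates of a cube determines those translates: its lexicographically least point identifies one of them, which we remove, and we repeat. Hence $G$ permutes the $Q_i$. The same observation in dimension $d-1$ shows that the cubes meeting a face of $Q$ are exactly the $k^{d-1}$ grid cubes along it.

By induction, the set $\partial W_m$ of words whose cubes meet $\partial Q$ indexes all boundary cubes of the $k^{-m}$-grid. All other $m$-cubes lie in $[k^{-m},1-k^{-m}]^d$. It follows that $\partial Q\subset K$, that $K\cap Q_w=K_w$, and that $K$ is connected and $G$-invariant. Also $N>k^{d-1}$, the measure $\mu$ is Ahlfors $d_H$-regular, and $\mu(\partial Q_w)=0$.

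Fix $c_0\in(0,1)$ smaller than all positive distances between the $Q_i$ and all positive side lengths of the boxes $Q_i\cap Q_{i'}$. For $v,w\in W_m$ write $v\sim w$ if $\operatorname{dist}(Q_v,Q_w)<c_0k^{-m}$, allowing $v=w$. Each word has boundedly many neighbours. Call $v\neq w$ *linked* if $Q_v\cap Q_w$ contains an axis-parallel $j$-dimensional cube of side $c_0k^{-m}/3$.

**Lemma 1.** *Any two neighbours are joined by a chain of at most $C$ links.*

*Proof.* After deleting the common prefix, we may assume that $v,w\in W_m$ begin with different letters $i,i'$. Take $x\in Q_v$ and $y\in Q_w$ with $|x-y|<c_0k^{-m}$. Then $Q_i$ and $Q_{i'}$ meet, and they have a common point $z$ whose coordinates lie between those of $x$ and $y$.

Join $Q_i$ to $Q_{i'}$ by distinct first-level cubes containing $z$, with consecutive intersections of dimension at least $j$. Each intersection contains a $j$-cube through $z$ of side $c_0k^{-m}$. The two adjacent $k^{-m}$-grids each cut each of its sides at most once. So a subcube one third as large lies in a single boundary $m$-cube of each of the two first-level cubes. This gives a link within distance $k^{-m}$ of $z$.

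The cubes $Q_v$ and $Q_w$ are also boundary subcubes of $Q_i$ and $Q_{i'}$, since they are at distance less than $k^{-m}$ from $z$. Finally, two boundary subcubes of one cube at distance $O(k^{-m})$ are joined by boundedly many face-to-face steps along its boundary. ∎

The set $\bigcup_i\partial Q_i\subset K$ is a connected finite union of boxes containing $\partial Q$. Summing a geometric series shows that each $m$-cell has intrinsic diameter at most $Ck^{-m}$. By Lemma 1, $K$ is quasiconvex.

**Interpolation.** For Lipschitz $u$ put $\ell_w(u)=\operatorname{Lip}(u^w)$ and $\Lambda_m(u)=\sum_{w\in W_m}\ell_w(u)^p$. Normalize the functions $(1-k^m\operatorname{dist}(\cdot,Q_w)/c_0)^+$, $w\in W_m$, to a partition of unity $(\varphi_w)$ on $K$. For $a\in\mathbb R^{W_m}$ let $Pa=\sum_w a_w\varphi_w$. Then
$$\sup_{K_w}|Pa-a_w|+\ell_w(Pa)\le C\max_{v\sim w}|a_v-a_w|.\tag{1}$$
If $a$ is constant on the cubes meeting a face of $Q$, then $Pa$ equals that constant on the face.

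Let $P_mf=Pa$ with $a_w=\int f^w\,d\mu$. These operators are contractions on $L^\infty$ and uniformly bounded on $L^p$. We have $P_mf\to f$ uniformly for continuous $f$, and hence in $L^p$ for $f\in L^p$. By (1),
$$\Lambda_m(P_mf)\le CD_m(f),\qquad D_m(f):=\sum_{v\sim w\in W_m}\iint|f^v(x)-f^w(y)|^p\,d\mu\,d\mu.\tag{2}$$

## 3. Extending Lipschitz boundary values

In §§3–4 we treat two families of $p$-energies together:

- **(O)** $E_n(f)=\sum_{w\in W_n}(\operatorname{osc}_{K_w}f)^p$, for $n\ge0$;
- **(S)** $E_n=r^nE$, for $n\in\mathbb Z$, where $E$ is self-similar with factor $r$.

In case (O), (E1) is clear. For (E2), the pair $(\operatorname{osc}(f\vee g),\operatorname{osc}(f\wedge g))$ has sum and maximum at most those of $(\operatorname{osc}f,\operatorname{osc}g)$, and $t^p$ is convex and increasing.

Put $\|f\|_n=E_n(f)^{1/p}$, and let $\kappa_n<\infty$ be its infimum over competitors. Given $n$, call $m\ge0$ *admissible* if $E_{n-m}$ is defined. Then $E_n(f)=\sum_{w\in W_m}E_{n-m}(f^w)$. In §§3–4 all constants depend only on $d,k,p$.

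For positive weights with $\sum\lambda_t=1$ we have $(\sum a_t)^p\le\sum\lambda_t^{1-p}a_t^p$. So (E1) implies $\|g\|_n\le\sum\|f_t\|_n$ whenever $|g(x)-g(y)|\le\sum|f_t(x)-f_t(y)|$. In particular, $\|\cdot\|_n$ satisfies the triangle inequality, ignores constants and decreases under truncation. We also have locality:
$$f,g\in C(K),\quad g(x)\in\{0,f(x)\}\ \ \forall x\quad\Longrightarrow\quad\|g\|_n\le\|f\|_n.\tag{3}$$
Indeed, cells are connected, so on a cell where $f$ has no zero, either $g\equiv0$ or $g\equiv f$. On the other cells, the range of $g$ lies in that of $f$. This proves (3) for (O). For (S), let $\phi(t)=\operatorname{sgn}(t)(|t|-\varepsilon)^+$. On every sufficiently small cell, $\phi(g)$ equals $0$ or $\phi(f)$. Hence $E(\phi(g))\le E(f)$, and we let $\varepsilon\to0$.

Let $R_a\in G$ be the reflection $x_a\mapsto1-x_a$. Let $\tau_a$ exchange $x_1$ and $x_a$, with $\tau_1=\mathrm{id}$.

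**Lemma 2.** *$\kappa_{n+1}^p\ge\alpha\kappa_n^p$, where $\alpha=2k^{d-1-p}$.*

*Proof.* Along the faces $x_2=0$ and $x_2=1$ there are $2k^{d-2}$ disjoint rows $i_1,\dots,i_k$ of cubes from $F$ to $F'$. For a competitor $h$ and one such row, let $g=\sum_th^{i_t}$. By telescoping, $g(x+e_1)-g(x)=1$ on $F$. So $(1+g-g\circ R_1)/2$ truncates to a competitor, and
$$\kappa_n^p\le E_n(g)\le k^{p-1}\sum_tE_n(h^{i_t}).$$
Sum over the rows. ∎

**Lemma 3 (filling).** *Let $u$ be Lipschitz on $K$, let $m$ be admissible, and let $\varepsilon>0$. There is $g\in C(K)$ with $g=u$ on $\partial Q_w$ and $|g-u|\le\ell_w(u)$ on $K_w$ for all $w\in W_m$, such that*
$$E_n(g)\le C(\kappa_{n-m}^p+\varepsilon)\Lambda_m(u).$$

*Proof.* Working cell by cell, we may assume that $m=0$ and that $u$ is $1$-Lipschitz on $Q$. The bound on $|g-u|$ follows at the end by truncating $g$ to the range of $u$.

For each admissible $t$, Lemma 2 gives a competitor $h_t$ with $E_{n-t}(h_t)\le\alpha^{-t}(\kappa_n^p+\varepsilon)$. By averaging, make $h_t$ invariant under $R_2,\dots,R_d$. In case (O) take $h_n=x_1$, which is optimal for $E_0$.

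The map $H_t=(h_t\circ\tau_a)_{a=1}^d:K\to Q$ sends each face into itself. It satisfies $H_t(x+e_a)=H_t(x)+e_a$ when $x_a=0$. Therefore the maps $\Psi_wH_t\Psi_w^{-1}$, $w\in\partial W_t$, glue to a continuous map $\Phi_t$ on the shell $\bigcup_{w\in\partial W_t}K_w$.

For $t\ge1$, the function $\chi_t=1-k^t\operatorname{dist}(\Phi_t,\partial Q)$ takes values in $[0,1]$. It equals $1$ on $\partial Q$ and $0$ on the inner boundary of the shell. So
$$g_t=\chi_t\,(u\circ\Phi_t-u\circ\Phi_{t-1})$$
extends continuously by zero to the other $t$-cells. Since $|\Phi_t-\Phi_{t-1}|\le k^{1-t}$, we have $|g_t|\le k^{1-t}$, and on the shell
$$|g_t(x)-g_t(y)|\le(k+1)|\Phi_t(x)-\Phi_t(y)|+|\Phi_{t-1}(x)-\Phi_{t-1}(y)|.$$
Applying (E1) on each cell of the shell gives
$$E_n(g_t)\le Ck^{t(d-1-p)}\big(E_{n-t}(h_t)+E_{n-t+1}(h_{t-1})\big)\le C2^{-t}(\kappa_n^p+\varepsilon).$$
Let $g=u\circ\Phi_0+\sum_{t\ge1}g_t$. On $\partial Q$ the partial sums equal $u\circ\Phi_t$. In case (O) the sum ends with $\Phi_n=\mathrm{id}$. In case (S) it converges uniformly, $\Phi_t\to\mathrm{id}$ on $\partial Q$, and lower semicontinuity gives the energy bound. ∎

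## 4. A universal Poincaré inequality on the boundary

Let $\Sigma$ be the set of the $k^{d-1}$ letters whose cubes meet $F$, and put
$$L_m=K\cap\{x_1\le k^{-m}\}=\bigcup_{w\in\Sigma^m}K_w.$$
Define the folding map $\Theta_m(x)=(\operatorname{dist}(k^mx_a,2\mathbb Z))_{a=1}^d$. Then $\Theta_{m+1}=\Theta_1\Theta_m$. On each $Q_w$ with $w\in\Sigma^m$, we have $\Theta_m=\gamma\Psi_w^{-1}$ for some $\gamma\in G$.

If $u\in C(K)$ equals a constant $c$ on $F'$, let $u^{[m]}$ be $u\circ\Theta_m$ on $L_m$ and $c$ elsewhere. This function is continuous, and
$$E_n(u^{[m]})=k^{m(d-1)}E_{n-m}(u).\tag{4}$$

**Lemma 4.** *For admissible $m$, the infimum $\kappa_n$ is unchanged if competitors are required to satisfy $h\le2^{-m}$ on $L_m$.*

*Proof.* Given a competitor $h$, first replace it by $(h+1-h\circ R_1)/2$, which equals $1/2$ on $\{x_1=1/2\}$. Then replace it by $h\wedge\frac12$ on $\{x_1\le1/2\}$. Neither step increases the energy; for the second, apply (3) to $h-\frac12$. So we may assume $h\le1/2$ on $L_1$.

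We use induction on $m$, for all $n$ at once. The case $m=0$ is trivial. Let $g$ be a competitor with $g\le2^{-m}$ on $L_m$ and $E_{n-1}(g)\le\kappa_{n-1}^p+\varepsilon$. Define $h'=h\wedge\frac12g^{[1]}$ on $L_1$ and $h'=h$ elsewhere. This is a competitor, and $h'\le2^{-m-1}$ on $L_{m+1}$.

For $i\in\Sigma$, the function $2(h\vee\frac12g^{[1]})\circ\Psi_i$ is a competitor. So (E2), applied on these cells, gives
$$E_n(h')\le E_n(h)+k^{d-1}2^{-p}\big(E_{n-1}(g)-\kappa_{n-1}^p\big)\le E_n(h)+C\varepsilon.\qquad∎$$

**Lemma 5.** *Let $s$ be admissible. For $0\le m\le s$, let $u_m\in C(K)$ have finite energy and vanish on $\{x_1\ge k^{-m}\}$. If $\sum_mu_m\ge a$ on $F$, then*
$$a\kappa_n\le2\sum_{m=0}^s2^{-m(1-1/p)}\|u_m\|_n.$$

*Proof.* Assume $a>0$ and $\kappa=\kappa_n>0$. By Lemma 4 there are functions $b_m$, of the form $(h-2^{-m})^+$, that vanish on $L_m$, equal $1-2^{-m}$ on $F'$, and satisfy $\|b_m\|_n\le\kappa+\varepsilon$. On each $m$-cell one of $b_m,u_m$ vanishes. Hence for $\lambda_m\ge0$,
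$$E_n(\lambda_mb_m-u_m)=\lambda_m^pE_n(b_m)+E_n(u_m).$$
The function $\sum_m(\lambda_mb_m-u_m)$ is at most $-a$ on $F$ and equals $\sum_m\lambda_m(1-2^{-m})$ on $F'$. Truncate it, normalize it to a competitor, and let $\varepsilon\to0$. This gives
$$\kappa\Big(a+\sum_m\lambda_m(1-2^{-m})\Big)\le\sum_m\big(\lambda_m^p\kappa^p+\|u_m\|_n^p\big)^{1/p}.$$
Choose $\lambda_m\kappa=2^{m/p}\|u_m\|_n$. The right side is then at most $\sum_m\lambda_m\kappa(1+2^{-m})$. Hence $a\kappa\le2\sum_m2^{-m}\lambda_m\kappa$, as claimed. ∎

Let $\sigma$ be the normalized surface measure on $\partial Q$, and put
$$V(f)=\Big(\iint|f(x)-f(y)|^p\,d\sigma(x)\,d\sigma(y)\Big)^{1/p}.$$

**Theorem 6.** *In both cases (O) and (S), $\ \kappa_nV(f)\le C(d,k,p)\,\|f\|_n$ for all $f\in C(K)$.*

*Proof.* Assume $\|f\|_n<\infty$.

*Step 1: oscillation on an orbit.* The reflections $\tau\in\{R_1,\tau_2,\dots,\tau_d\}$ generate $G$. Let $H_\tau$ be $\{x_1\le1/2\}$ for $\tau=R_1$, and $\{x_1\le x_a\}$ for $\tau=\tau_a$. Define
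$$U[f]=\sum_{\gamma\in G}\sum_\tau|f\circ\gamma-f\circ\gamma\circ\tau|\,\mathbf 1_{H_\tau}.$$
Each difference vanishes on the mirror $\partial H_\tau$. So $U[f]$ is continuous, and $\|U[f]\|_n\le C\|f\|_n$ by (3). Each $H_\tau$ contains $F$ and meets $F'$ only within its mirror. Hence $U[f]=0$ on $F'$. Following a simple path in the Cayley graph of $G$ gives
$$\operatorname{osc}_{Gy}f\le U[f](y)\qquad(y\in F).\tag{5}$$

*Step 2: chaining orbits.* Fix $x\in F$. For $w\in\Sigma^m$ put $x_w=\Psi_w(\Theta_mx)$ and $\mathcal O_w=\Psi_w(G\Theta_mx)$. Thus $x_w\in\mathcal O_w$ and $x_\emptyset=x$.

The point $\Theta_mx$ lies in some $Q_i$ with $i\in\Sigma$, where $\Theta_1=\gamma\Psi_i^{-1}$. Hence $x_w\in\mathcal O_{wi}$ for that $i$.

Next suppose that $i,i'\in\Sigma$ and $Q_{i'}=Q_i+e_a/k$. The point $z=\tau_a\Theta_{m+1}x$ has $z_a=0$, so $\Psi_i(R_az)=\Psi_{i'}(z)$. Hence $\mathcal O_{wi}$ and $\mathcal O_{wi'}$ intersect.

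So the sets $\mathcal O_{wi}$, $i\in\Sigma$, have a connected intersection graph. By (5), for every $i\in\Sigma$,
$$|f(x_w)-f(x_{wi})|\le\sum_{i'\in\Sigma}U[f^{wi'}](\Theta_{m+1}x).$$
Sum this along the address of a point $z\in F$ down to an admissible level $s$. Then take the $L^p$ norm in $z$ with respect to Lebesgue measure on $F$. We obtain
$$\|f(x)-f\|_{L^p(F)}\le C\sum_{m=1}^sU_m^{[m]}(x)+e_s(f),\tag{6}$$
where
$$U_m=\Big(k^{-m(d-1)}\sum_{w\in\Sigma^m}U[f^w]^p\Big)^{1/p},\qquad e_s(f)^p=k^{-s(d-1)}\sum_{w\in\Sigma^s}(\operatorname{osc}_{K_w}f)^p.$$
The function $U_m$ vanishes on $F'$. By (E1) and Step 1, $E_{n-m}(U_m)\le Ck^{-m(d-1)}E_n(f)$. So (4) gives $\|U_m^{[m]}\|_n\le C\|f\|_n$.

*Step 3: conclusion.* For $x\in F$,
$$V(f)\le2\|f(x)-f\|_{L^p(\sigma)}\le2U[f](x)+2\sum_{\gamma\in G}\|f(\gamma x)-f\circ\gamma\|_{L^p(F)}.$$
Apply (6) to each $f\circ\gamma$. This yields functions $u_0,\dots,u_s$ as in Lemma 5, with $\|u_m\|_n\le C\|f\|_n$ and $a=V(f)-2\sum_\gamma e_s(f\circ\gamma)$. Therefore
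$$\kappa_nV(f)\le C\|f\|_n+2\kappa_n\sum_\gamma e_s(f\circ\gamma).$$
In case (S) let $s\to\infty$; then $e_s\to0$ by uniform continuity. In case (O) take $s=n$. Then $e_n(f\circ\gamma)^p\le k^{-n(d-1)}E_n(f)$, while $\kappa_n^p\le k^{n(d-1)}$ by (4) with $u=x_1$. ∎

## 5. Contacts and the scaling factor

From now on $\|\cdot\|_n$ and $\kappa_n$ refer to case (O), and $\kappa(E)$ denotes $\kappa_0$ in case (S). Constants depend on $K$ and $p$.

**The factor $\rho$.** Let $h$ be a competitor and $m\ge1$. For $w\in W_m$ let $a_w$ be a value of $h$ on $K_w$, chosen on $F\cup F'$ when possible. By Lemma 1 and (1), $Pa$ is a competitor with $\Lambda_m(Pa)\le C\|h\|_m^p$. Filling it by Lemma 3 gives
$$\kappa_{m+n}\le C\kappa_m\kappa_n.\tag{7}$$
By Fekete's lemma, $\rho$ exists and $\kappa_n^p\ge\rho^n/C$. Lemma 2 and the competitor $x_1$ give $2k^{d-1-p}\le\rho\le Nk^{-p}$.

We record two consequences of (2). First,
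$$f\in C(K),\quad f=0\text{ near }F,\quad f=1\text{ near }F',\quad D_m(f)=O(r^m)\quad\Longrightarrow\quad\rho\le r.\tag{8}$$
This holds because $P_mf$ truncates to a competitor for large $m$.

Second, let $E$ be self-similar with factor $r$, and let $f\in C(K)$. Fill $P_mf$ at level $m$, with $\varepsilon=\varepsilon_m$ tending to $0$ fast enough. By (1), the filled functions converge uniformly to $f$. Hence
$$E(f)\le C\liminf_m\big(\kappa(E)^pr^{-m}D_m(f)\big).\tag{9}$$
In particular $\kappa(E)>0$.

**Traces on contacts.** Put $\bar f_w=\int f^w\,d\sigma$. Let $M(f)$ be the supremum of $\|f-\bar f_\emptyset\|_{L^p(\lambda)}$, where $\lambda$ is either $\mu$ or the uniform probability measure on an axis-parallel $j$-cube of side $c_0/3$ in $\partial Q$. If $v,w$ are linked, averaging over their common $j$-cube gives $|\bar f_v-\bar f_w|\le M(f^v)+M(f^w)$. So for $v\sim w$,
$$|\bar f_v-\bar f_w|^p+\iint|f^v(x)-f^w(y)|^p\,d\mu\,d\mu\le C\sum_uM(f^u)^p,\tag{10}$$
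where $u$ runs through the chain of Lemma 1. Each cell belongs to boundedly many of these chains.

Put $V_l(f)=(\sum_{w\in W_l}V(f^w)^p)^{1/p}$. For $0\le n\le\infty$ put
$$X_n(f)=\sum_{l=0}^nk^{-jl/p}V_l(f)+k^{-jn/p}\|f\|_n,$$
with the last term omitted when $n=\infty$.

**Lemma 7.** *$M(f)\le CX_n(f)$ for all $f\in C(K)$ and $0\le n\le\infty$.*

*Proof.* Minkowski's inequality gives
$$\Big(\sum_{w\in W_l}X_{n-l}(f^w)^p\Big)^{1/p}\le k^{jl/p}X_n(f).\tag{11}$$
If $i\in\partial W_1$, then a face of $Q_i$ lies in $\partial Q$. Averaging over that face gives
$$|\bar f_i-\bar f_\emptyset|\le C\big(V(f)+V(f^i)\big).\tag{12}$$

First let $\lambda$ be uniform on a $j$-cube, so that $\lambda(Q_w)\le Ck^{-jl}$ for $w\in W_l$. The address of a point $z\in\partial Q$ uses only letters of $\partial W_1$. Telescope $f(z)-\bar f_\emptyset$ through the averages $\bar f_w$ along this address. By (12), the $l$-th increment has $L^p(\lambda)$ norm at most $Ck^{-jl/p}(V_{l-1}(f)+V_l(f))$. The remainder at level $n$ has norm at most $Ck^{-jn/p}\|f\|_n$, and it also tends uniformly to $0$ as $n\to\infty$. This proves the bound for these $\lambda$.

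Now let $n\ge1$. Every first-level cube is joined to a boundary cube by links. So the case just proved, together with (11) and (12), gives $|\bar f_i-\bar f_\emptyset|\le CX_n(f)$ for every letter $i$. Telescoping in $L^p(\mu)$ and using (11), we get
$$\|f-\bar f_\emptyset\|_{L^p(\mu)}\le C\sum_{l\ge0}(k^j/N)^{l/p}X_n(f).$$
This is also trivially true for $n=0$. The series converges because $N>k^{d-1}$. ∎

## 6. Construction: proof of Theorem B(a),(b)

Assume $(*)$ throughout this section.

**Multiplicativity.** Theorem 6 and (7) give, for $l\le n$,
$$V_l(f)\le C\|f\|_n/\kappa_{n-l}\le C\kappa_l\|f\|_n/\kappa_n.$$
By $(*)$, the series $\sum_lk^{-jl/p}\kappa_l$ converges. So Lemma 7 yields
$$M(f)\le C\|f\|_n/\kappa_n.\tag{13}$$
Let $h$ be a competitor and $m\ge1$. For $w\in W_m$, set $a_w=0$ if $Q_w$ meets $F$, $a_w=1$ if it meets $F'$, and $a_w=\bar h_w$ otherwise. Then $|a_w-\bar h_w|\le CV(h^w)$. By (1), (10), (13) and Theorem 6,
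$$\kappa_m\le\|Pa\|_m\le C\|h\|_{m+n}/\kappa_n.$$
Thus $\kappa_m\kappa_n\le C\kappa_{m+n}$. With (7), this gives $\kappa_n^p\asymp\rho^n$.

**The space.** Put $I_m=\rho^{-m}D_m$, $J_m=\rho^{-m}V_m^p$ and $[f]=\sup_mI_m(f)$. The set $\bigcup_{v\sim w}K_v\times K_w$ lies between $\{|x-y|<c_0k^{-m}\}$ and $\{|x-y|<3k^{-m}\}$. So $\mathcal B=\{f\in L^p:[f]<\infty\}$, which is a Banach space under $(\|f\|_{L^p}^p+[f])^{1/p}$.

By (10), (13) and Theorem 6,
$$I_l(f)+J_l(f)\le C\rho^{-n}\|f\|_n^p\qquad(f\in C(K),\ l\le n).\tag{14}$$
Apply this to $P_nf$, use (2), and let $n\to\infty$:
$$[f]\le C\liminf_nI_n(f)\quad(f\in L^p),\qquad\sup_lJ_l(f)\le C[f]\quad(f\in C(K)).\tag{15}$$
Hence the limit of $(\|f\|_{L^p}^p+I_n(f))^{1/p}$ along a free ultrafilter is an equivalent norm on $\mathcal B$. Each term is the $L^p$ norm of a linear image of $f$, so the limit satisfies Clarkson's inequalities. Therefore $\mathcal B$ is reflexive. In particular, a bounded sequence in $\mathcal B$ that converges in $L^p$ converges weakly in $\mathcal B$.

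**Density of continuous functions.** Let $u$ be Lipschitz and fix $m$. For each $n\ge m$, fill $u$ at level $m$ for the energy $\|\cdot\|_n^p$. Take a weak $L^p$ limit point $g$ of these fillings. Each $I_l$ is convex and continuous on $L^p$, so (14) gives
$$[g]\le C\rho^{-m}\Lambda_m(u),\qquad|g-u|\le\ell_w(u)\ \text{ a.e. on }K_w\quad(w\in W_m).\tag{16}$$

Let $\delta(f)$ be the $L^\infty$ distance from $f$ to $C(K)$. We claim that for $f\in\mathcal B\cap L^\infty$ and $\varepsilon>0$ there is $f'$ with
$$\|f'-f\|_{\mathcal B}\le\varepsilon,\qquad\delta(f')\le\varepsilon,\qquad\|f'-f\|_\infty\le2\delta(f)+2\varepsilon.\tag{17}$$
To see this, apply (16) to $P_mf$ at level $m+s$, and call the result $g_m$. On $K_w$, $w\in W_m$, we have
$$|g_m-P_mf|\le k^{-s}\ell_w(P_mf)\le Ck^{-s}\|f\|_\infty.$$
Fix $s$ so that the last quantity is at most $\varepsilon$. By (2), $[g_m]\le C_s[f]$ and
$$\|g_m-P_mf\|_{L^p}^p\le C(\rho/N)^m[f]\to0.$$
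So $g_m\to f$ weakly in $\mathcal B$. Also $\delta(g_m)\le\varepsilon$ and $\limsup_m\|P_mf-f\|_\infty\le2\delta(f)$. By Mazur's lemma, a convex combination of $g_m$ with large indices satisfies (17).

Iterate (17) with $\varepsilon/2,\varepsilon/4,\dots$. The limit is continuous. It lies within $\varepsilon$ of $f$ in $\mathcal B$ and within $2\delta(f)+4\varepsilon$ of $f$ in $L^\infty$.

Truncations of any $f\in\mathcal B$ converge weakly to $f$, so $\mathcal B\cap L^\infty$ is dense in $\mathcal B$. By (16), every Lipschitz function is an $L^\infty$ limit of elements of $\mathcal B$. Both density statements follow, which proves (a).

**The energy.** Let $\theta=(\rho/k^j)^{1/p}<1$. For $f\in C(K)$, inequality (10), Lemma 7 with $n=\infty$, and the Minkowski and Hölder inequalities give
$$I_m(f)\le C\sum_{l\ge0}\theta^lJ_{m+l}(f).\tag{18}$$
Fix a Banach limit $\operatorname{LIM}$. For $f\in C(K)$ define
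$$\mathcal E_p(f)=\operatorname*{LIM}_{m\to\infty}J_m(f)=\operatorname*{LIM}_{m\to\infty}\ \rho^{-m}\sum_{w\in W_m}\iint|f^w(x)-f^w(y)|^p\,d\sigma\,d\sigma$$
if this sequence is bounded, and $\mathcal E_p(f)=\infty$ otherwise. By (15), (18) and shift invariance,
$$\mathcal E_p(f)\asymp\sup_mJ_m(f)\asymp[f].$$

Each $J_m$ is a $p$-energy, and $\sum_iJ_m(f^i)=\rho J_{m+1}(f)$. So $\mathcal E_p$ is a nonzero $p$-energy with $\sum_i\mathcal E_p(f^i)=\rho\,\mathcal E_p(f)$. By (a), it is finite on a dense set and extends to a continuous convex functional on $\mathcal B$. By reflexivity, it is lower semicontinuous under $L^p$ convergence. Thus $\mathcal E_p$ is self-similar.

For (PI), take the largest $m\ge0$ with $2s\le c_0k^{-m}$, or $m=0$ if there is none. The $m$-cells meeting $B$ are pairwise neighbours, and their chains lie in $AB$ for a fixed $A$. Lemma 7 gives $M(f)^p\le C\mathcal E_p(f)$. Hence (10) gives
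$$\int_B|f-f_B|^p\,d\mu\le CN^{-m}\sum_{u\in W_m,\ K_u\subset AB}\mathcal E_p(f^u)\le C(\rho/N)^m\Gamma_f(AB),$$
and $(\rho/N)^m\asymp s^\beta$.

For (Cap), take a $4/s$-Lipschitz function that equals $1$ on $\frac54B$ and $0$ off $\frac74B$. Fill it by Lemma 3, for $\mathcal E_p$, at the first level $m$ with $k^{-m}\le s/8$. The result is a cutoff function of energy at most $C\rho^{-m}\le Cs^{d_H-\beta}$. This proves (b). ∎

## 7. Rigidity and necessity

Let $E$ be self-similar with factor $r$. Theorem 6 gives $V_l(f)^p\le C\kappa(E)^{-p}r^lE(f)$. If $r<k^j$, then Lemma 7 and (10) give
$$D_m(f)\le C\big(1-(r/k^j)^{1/p}\big)^{-p}\,\kappa(E)^{-p}\,r^mE(f).\tag{19}$$
By density and truncation, some function of finite energy equals $0$ near $F$ and $1$ near $F'$. So (8) yields
$$r<k^j\quad\Longrightarrow\quad\rho\le r.\tag{20}$$

**Proof of Theorem B(c).** Assume $(*)$. If $r>\rho$, then (9) shows that $E$ vanishes on the dense set $\mathcal B\cap C(K)$. By lower semicontinuity $E\equiv0$, which is excluded. So $r\le\rho<k^j$, and (20) gives $r=\rho$. Now (9) and (19) give $E(f)\asymp\kappa(E)^p[f]$, with constants depending only on $K$ and $p$. ∎

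**Necessity of $(*)$.** If $j=d-1$, then $(*)$ always holds. So assume $j\le d-2$.

By maximality of $j$, there is a point $x$ at which the first-level cells containing $x$ split into two nonempty classes with all cross-intersections of dimension at most $j$. Let $A_1,A_2$ be the unions of the two classes, and let $Z=A_1\cap A_2$. This is a finite union of boxes of dimension at most $j$. Choose a ball $B_0$ centred at $x$ with $3B_0\subset A_1\cup A_2$.

Suppose that $E$ satisfies (PI). We first show that the following is impossible:

> (†) There are continuous functions $0\le\eta\le1$, equal to $1$ near $Z$ and supported arbitrarily close to $Z$, with arbitrarily small energy.

Fix $\psi$ of finite energy, equal to $1$ on $B_0$ and $0$ off $2B_0$. Put $f=(1-\eta)\psi\mathbf 1_{A_1}$. This function is continuous, and it has finite energy by (E1) and (3). Applying (3) on cells inside $B_0$ gives $\Gamma_f(B_0)\le E(\eta)\to0$. But $f\to\mathbf 1_{A_1}$ in $L^p(B_0)$, and this limit is not a.e. constant on any ball centred at $x$. This contradicts (PI).

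Now suppose that $r\ge k^j$. Fill $1\wedge(3-k^m\operatorname{dist}(\cdot,Z))^+$ at level $m$ and truncate it to $[0,1]$. The result $\eta_m$ equals $1$ within distance $k^{-m}$ of $Z$ and vanishes beyond distance $4k^{-m}$. Only $O(k^{jm})$ cells contribute to its energy, so
$$E(\eta_m)\le C_E\,k^{jm}r^{-m}\le C_E.$$
On each sufficiently small cell, at most one of $\eta_{m+2},\eta_{m+4},\dots,\eta_{m+2s}$ is nonconstant. So their average has energy at most $C_Es^{1-p}$, which gives (†).

Hence $r<k^j$, and (20) gives $(*)$. Theorem B is proved. ∎

## 8. Proof of Theorem A

Take $p=2$. Since $2k^{d-3}\le\rho<k^{d-2}$, condition $(*)$ is equivalent to $j\ge d-2$. The same bounds give the stated range of $d_H-d_W=\log_k\rho$.

**(1)⇒(2).** Let $\mathcal E$ be the extension of $\mathcal E_2$ to $\mathcal F=\mathcal B$. It is quadratic and $G$-invariant, and it is closed because $\mathcal E\asymp[\,\cdot\,]$. It is regular by Theorem B(a). It is Markovian by (E1), density and lower semicontinuity. It is conservative because $\mathcal E(1)=0$, and irreducible because $I_0\le C\mathcal E$ is a spectral gap inequality. So it is an SsDF.

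Let $f,g\in\mathcal F\cap C(K)$, with $g$ constant near $\operatorname{supp}f$. On each small cell one of them is constant, so $\mathcal E(f,g)=0$ by self-similarity. Hence $\mathcal E$ is strongly local.

The energy measure is determined by $\int g\,d\Gamma(f)=\mathcal E(f,fg)-\frac12\mathcal E(f^2,g)$. For continuous $f\in\mathcal F$, self-similarity therefore gives
$$\Gamma(f)=\rho^{-m}\sum_{w\in W_m}(\Psi_w)_*\Gamma(f^w),$$
so $\Gamma_f(U)\le\Gamma(f)(U)$. Thus (PI) holds with the energy measure, and it extends to $\mathcal F$ by density. Condition (Cap) holds as well, and $K$ is quasiconvex. So (HK) follows from [EB].

**(2)⇒(3)** is trivial.

**(3)⇒(1).** By [EB], the given form $\mathcal E'$ satisfies (PI) and (Cap) with some exponent $\beta$. Put $r=Nk^{-\beta}$. Summing (PI) over balls of radius $3k^{-m}$ gives $D_m(f)\le Cr^m\mathcal E'(f)$. By regularity and (8), $r\ge\rho>k^{d-3}$.

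Suppose that $j\le d-3$, and take $Z$ as in §7. Cover $Z$ by $O(k^{jm})$ balls of radius $k^{-m}$, and let $\eta$ be the maximum of their cutoff functions. Then $\mathcal E'(\eta)\le Ck^{jm}r^{-m}\to0$, so (†) holds.

The contradiction of §7 applies again. Indeed, the support of $(1-\eta)\psi$ splits into two disjoint compact sets, one in $A_1$ and one in $A_2$. By regularity, $f=(1-\eta)\psi\mathbf 1_{A_1}$ lies in the domain of $\mathcal E'$. Locally in $B_0$, $f$ equals $0$ or $1-\eta$. So strong locality gives $\Gamma(f)(B_0)\le\mathcal E'(\eta)\to0$, contradicting (PI).

**Uniqueness.** Assume (1), and let $(\mathcal E',\mathcal F')$ be a $G$-invariant SsDF with transition kernel $p'_t$. Since it is conservative,
$$\mathcal E'(f)=\lim_{t\downarrow0}\frac1{2t}\iint(f(x)-f(y))^2\,p'_t(x,dy)\,d\mu(x),$$
with value $\infty$ off $\mathcal F'$. This gives (E1) and (E2). By closedness, regularity and irreducibility, the restriction of $\mathcal E'$ to $C(K)$ is a self-similar $2$-energy. By Theorem B(c) and regularity, it has factor $\rho$, its domain is $\mathcal F'=\mathcal B$, and $\mathcal E'\asymp\mathcal E$.

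Let $\lambda>0$ be the infimum of $\mathcal E'(f)/\mathcal E(f)$ over nonconstant $f\in\mathcal B\cap C(K)$. For $0<\varepsilon<\lambda$ put
$$\mathcal E''=\mathcal E'-(\lambda-\varepsilon)\mathcal E.$$
This quadratic form is $G$-invariant, satisfies the self-similarity identity, and is comparable to $\mathcal E$.

It is also Markovian. For $f\in\mathcal B\cap C(K)$ put $f^\#=(f\vee0)\wedge1$ and $f_t=(f-1-t)^+-(f+t)^-$. On each cell where $\operatorname{osc}f<t$, one of $f^\#,f_t$ is constant. So $\mathcal E''(f^\#,f_t)=0$. As $t\downarrow0$, $f_t\to f-f^\#$ weakly in $\mathcal B$. Hence
$$\mathcal E''(f)=\mathcal E''(f^\#)+\mathcal E''(f-f^\#)\ge\mathcal E''(f^\#),$$
and this inequality extends to $\mathcal B$ by closure.

So $\mathcal E''$ is a $G$-invariant SsDF, and $\inf\mathcal E''/\mathcal E=\epsilon$ with $\epsilon=\varepsilon$. The constant in Theorem B(c) does not depend on the form, so $\mathcal E''\le C^2\varepsilon\,\mathcal E$. Letting $\varepsilon\to0$ gives $\mathcal E'=\lambda\mathcal E$. ∎

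## References

- [BB] M. T. Barlow, R. F. Bass, *Brownian motion and harmonic analysis on Sierpinski carpets*, Canad. J. Math. 51 (1999), 673–744.
- [BBKT] M. T. Barlow, R. F. Bass, T. Kumagai, A. Teplyaev, *Uniqueness of Brownian motion on Sierpiński carpets*, J. Eur. Math. Soc. 12 (2010), 655–701.
- [CQ1] S. Cao, H. Qiu, *Dirichlet forms on unconstrained Sierpinski carpets*, arXiv:2104.01529.
- [CQ2] S. Cao, H. Qiu, *Uniqueness and convergence of resistance forms on unconstrained Sierpinski carpets*, arXiv:2403.17311.
- [CQ3] S. Cao, H. Qiu, *Dirichlet forms on unconstrained Sierpinski carpets in $\mathbb R^3$*, arXiv:2305.09292.
- [EB] S. Eriksson-Bique, *On the resistance conjecture*, arXiv:2602.05477.
- [GT] A. Grigor'yan, A. Telcs, *Two-sided estimates of heat kernels on metric measure spaces*, Ann. Probab. 40 (2012), 1212–1284.
- [KS] N. Kajino, R. Shimizu, *Contraction properties and differentiability of $p$-energy forms with applications to nonlinear potential theory on self-similar sets*, arXiv:2404.13668.
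- [Ki] J. Kigami, *Conductive homogeneity of compact metric spaces and construction of $p$-energy*, Mem. Eur. Math. Soc. 5 (2023).
- [KZ] S. Kusuoka, X. Y. Zhou, *Dirichlet forms on fractals: Poincaré constant and resistance*, Probab. Theory Related Fields 93 (1992), 169–196.
- [Mu] M. Murugan, *Poincaré inequalities on generalized Sierpiński carpets*, arXiv:2612.16067.
- [MS] M. Murugan, R. Shimizu, *First-order Sobolev spaces, self-similar energies and energy measures on the Sierpiński carpet*, arXiv:2308.06232.
- [Y] M. Yang, *On the uniqueness of $p$-energy on the Sierpiński carpet*, arXiv:2610.26720.
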